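\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks[2]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{quotedtheorem}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rad}{rad}
\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\mathsf R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Lipschitz--Killing curvature integrals on geodesic balls}
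\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that a lower sectional curvature bound forces the curvature
tensor to be dominated, pointwise, by the square of the Hessian of a
uniformly Lipschitz convex function. This holds along a noncollapsed
sequence near each limit point whose space of directions has radius
greater than $\frac\pi2$, in particular wherever the volume density
exceeds one half. There it extends Petrunin's scalar curvature estimate
to $L^1$ bounds for all exterior powers of the curvature tensor, and it
gives the corresponding case of Alesker's conjecture on intrinsic
volumes. On a nonnegatively curved manifold with asymptotic volume ratio
$v>\frac12$, the $k$th power has integral at most $C(1-v)^kr^{n-2k}$ on
every ball of radius $r$. In particular, the Gauss--Bonnet integrand is
absolutely integrable in every even dimension. For $v$ close to one, we
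prove in every dimension the sharp inequality
$\lim r^{2-n}\int_{B_p(r)}S\le2n\omega_n(1-v)$, with no remainder term
and without assuming a pole.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

All Riemannian manifolds $(M^n,g)$ below are smooth, connected and
complete, have no boundary, and have dimension $n\ge3$. The sectional and
scalar curvatures are $K$ and $S$, and $\omega_n$ is the volume of the
unit ball of $\R^n$. For $p\in M$ we put
\[
 \rho=d(p,\cdot),\qquad I_p(r)=\int_{B_p(r)}S\dd\mu_g,\qquad
 v=\lim_{r\to\infty}\frac{\Vol B_p(r)}{\omega_nr^n},
\]
the last when $K\ge0$. We regard the curvature tensor as a double form
$\cR$ and write $\cR^k$, $1\le k\le\frac n2$, for its exterior powers
(Section~\ref{sec:forms}). The trace $L_k$ of $\frac{1}{k!}\cR^k$ is the
$k$th Lipschitz--Killing curvature. Thus
\[
 L_1=\frac12S,\qquad L_2=\frac18\bigl(|\Rm|^2-4|\Ric|^2+S^2\bigr),
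\]
and $(2\pi)^{-k}L_k$ is the Gauss--Bonnet integrand when $n=2k$. On a
closed manifold, $(2\pi)^{-k}\int L_k$ is the intrinsic volume
$V_{n-2k}$.

Yau \cite[Problem~9]{Yau92} proposed to generalize the Cohn--Vossen
inequality \cite{CV35} by bounding scale-invariant integrals of the
elementary symmetric functions of the Ricci tensor. In degree one,
Petrunin \cite{Pet09} proved $I_p(1)\le C(n)$ under $K\ge-1$, and
Lebedeva--Petrunin \cite{LP24} proved weak continuity of the curvature
under noncollapsed convergence. Under a lower Ricci bound the estimate
fails in general \cite{HZ26,Xu26a} and holds without collapse
\cite{NC26}. In degree two it already fails for the product of a nonflat
convex surface with $\R^{n-2}$.

The Lipschitz--Killing curvatures are the natural substitutes in higher
degree. Alesker \cite[Conjecture~3.1]{Ale18}, in a joint project with
Petrunin, conjectured that all intrinsic volumes of a closed manifold
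are bounded in terms of its dimension, its diameter, and a lower bound
for $K$. The cases recorded there as known are the volume, the total
scalar curvature, and the Euler characteristic. One obstacle is the lack
of a sign. Milnor's observation \cite{Che55,BG64} gives $L_2\ge0$ when
$K\ge0$, and it leads to finite total curvature in dimension four
\cite{Poo74,Wal75,GW76}. Geroch \cite{Ger76} showed that $K\ge0$ does not
determine the sign of $L_3$. From dimension six on, the Gauss--Bonnet
formula alone therefore says nothing about total absolute curvature.

The same obstacle limits the known sharp constants. For noncompact $M$
with $K\ge0$, Xu \cite{Xu26b} showed that
\begin{equation}\label{eq:limit}
 \mathcal L=\lim_{r\to\infty}r^{2-n}I_p(r)
\end{equation}
exists. When $v>0$, he proved
\begin{equation}\label{eq:CV}
 \mathcal L\le2n\omega_n(1-v)=4\pi\omega_{n-2}(1-v)
\end{equation}
for $n\le6$, and for all $n$ if $M$ has a pole. Sharp bounds are also
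known for convex hypersurfaces \cite{HuZ26} and for closed manifolds with
curvature operator at least one \cite{GLL26,Xu26b}. In general dimension,
Jiang--Li \cite{JL26} obtained $I_p(r)\le C(n)(1-v)r^{n-2}$. For $v$
close to one, Hu \cite[Theorem~1.1]{Hu26} improved this to
\begin{equation}\label{eq:Hu}
 I_p(r)\le\bigl[2n\omega_n(1-v)+C_n(1-v)^2\bigr]r^{n-2},
\end{equation}
and showed that the quadratic term cannot be dropped at finite radius.

Our first result replaces the missing sign by a pointwise comparison with
a convex function. For a symmetric bilinear form $P$ and a tangent plane
$\sigma$, let $\det P|_\sigma$ be the determinant of its restriction in
an orthonormal basis. The radius of a compact metric space $\Sigma$ is
$\rad\Sigma=\min_\xi\max_\zeta d(\xi,\zeta)$.

\begin{theorem}\label{thm:local}
Let $(M_i^n,p_i)$ have $K\ge-1$ and converge in the pointed
Gromov--Hausdorff sense to an $n$-dimensional Alexandrov space $(X,p)$.
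Suppose that the space of directions at $p$ satisfies
$\rad\Sigma_p>\frac\pi2$. There are $r,C>0$, depending only on $(X,p)$,
such that for all large $i$ the ball $B_{p_i}(r)$ carries a smooth
function $u_i$ with
\begin{equation}\label{eq:domination}
 |\nabla u_i|\le1,\qquad\Hess u_i>0,\qquad
 |K(\sigma)|\le C\det\Hess u_i|_\sigma
\end{equation}
for every tangent plane $\sigma$. Moreover, for all large $i$,
\[
 \int_{B_{p_i}(r)}|\cR^k|\dd\mu_{g_i}\le C,\qquad1\le k\le\frac n2.
\]
\end{theorem}

For a convex graph in $\R^{n+1}$, \eqref{eq:domination} follows from the
Gauss equation, and the integral bound reflects the injectivity of the
Gauss map. The theorem recovers both facts without an embedding. The
point $p$ need not be almost regular. By volume comparison, the
hypothesis holds whenever the volume density at $p$ exceeds $\frac12$. It
also holds at the vertex of any product of two-dimensional cones of angle
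greater than $\pi$.

\begin{corollary}\label{cor:Alesker}
Let $M^n$ be closed, with $K\ge-1$ and diameter at most $d_0$. Suppose
that, for some $r_0>0$ and $v_0>\frac12$, every ball of radius $r_0$ has
at least $v_0$ times the volume of a hyperbolic ball of that radius. Then
$\int_M|\cR^k|\dd\mu_g\le C(n,d_0,r_0,v_0)$ for $1\le k\le\frac n2$. In
particular, all intrinsic volumes of $M$ are bounded in terms of these
data.
\end{corollary}

In nonnegative curvature the estimates hold at every scale, with the
optimal power of the volume deficit.

\begin{theorem}\label{thm:global}
Let $M^n$ have $K\ge0$ and $v\ge v_0>\frac12$. There is $C=C(n,v_0)$ such
that every ball $B_p(r)$ carries a smooth function $u$ with
\begin{equation}\label{eq:global-domination}
 |\nabla u|\le1,\qquad\Hess u\ge\frac{g}{Cr},\qquad
 K(\sigma)\le C(1-v)\det\Hess u|_\sigma,
\end{equation}
and
\begin{equation}\label{eq:global}
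 \int_{B_p(r)}|\cR^k|\dd\mu_g\le C(1-v)^kr^{n-2k},
 \qquad1\le k\le\frac n2.
\end{equation}
In particular, if $n=2k$, then $\int_M|L_k|\dd\mu_g\le C(1-v)^k$.

If instead $K\ge0$, $v>0$, and the cross-section of the asymptotic cone
has radius greater than $\frac\pi2$, then
$r^{2k-n}\int_{B_p(r)}|\cR^k|\dd\mu_g$ stays bounded as $r\to\infty$.
\end{theorem}

The power $(1-v)^k$ is attained, up to a constant, by the product of
$\R^{n-2k}$ with $k$ copies of a convex surface.

Our last result proves \eqref{eq:CV} in all dimensions near maximal
volume growth. Thus the quadratic term in \eqref{eq:Hu} disappears at
infinity.

\begin{theorem}\label{thm:sharp}
For every $n\ge4$ there are $\delta_n,c_n>0$ such that, if $M^n$ has
$K\ge0$ and $1-v\le\delta_n$, then
\begin{equation}\label{eq:sharp}
 \mathcal L+c_n\limsup_{r\to\infty}r^{4-n}\int_{B_p(r)}L_2\dd\mu_g
 \le2n\omega_n(1-v).
\end{equation}
Since $L_2\ge0$, inequality \eqref{eq:CV} follows. For each such $v$,
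equality holds on the product of a convex surface with $\R^{n-2}$.
\end{theorem}

The proof of Theorem~\ref{thm:local} starts from finitely many convex
functions whose gradients positively span every tangent space. Adding
their positive combinations to a convex function $f$ produces a family of
minimum points. Along this family we find an exact identity, linear in
the curvature, which bounds $\int\cR\cdot(\Hess f)^{n-2}$. Optimal
transport then allows us to put the Monge--Amp\`ere measure of $f$
wherever the curvature is large, and the Hahn--Banach theorem converts
the resulting integral bounds into \eqref{eq:domination}. For
Theorem~\ref{thm:sharp}, we use the dominating function to absorb the
terms of order at least three in a Gauss--Bonnet identity into the
nonnegative term of order two.

Several ideas come from elsewhere. The bound for $\cR\cdot(\Hess
f)^{n-2}$ is an analogue of the Chern--Levine--Nirenberg inequality
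\cite{CLN69}, and the identity behind it resembles Abreu's formula
\cite{Abr98}. Testing a positive tensor against a Monge--Amp\`ere
potential is Serre's method of compensated integrability \cite{Ser18}.
Convex control of Christoffel symbols near Euclidean space is used in
\cite[Section~3]{Hu26}. Keeping the first two Gauss--Bonnet terms and
using the sign of the third is the strategy of \cite{Xu26b} and
\cite[Section~6]{Hu26}.

We do not settle either problem in full. Theorem~\ref{thm:local} covers
neither collapse nor points with $\rad\Sigma_p\le\frac\pi2$, and we do
not prove \eqref{eq:CV} for $n\ge7$ and arbitrary $v$.

Section~\ref{sec:forms} collects the algebra of double forms.
Section~\ref{sec:systems} constructs the spanning functions, and
Section~\ref{sec:minima} derives the identity along minimum points.
Section~\ref{sec:domination} proves Theorems~\ref{thm:local}
and~\ref{thm:global} and Corollary~\ref{cor:Alesker}.
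Section~\ref{sec:sharp} proves Theorem~\ref{thm:sharp}.

\section{Double forms and a Gauss--Bonnet identity}\label{sec:forms}

A double form of type $(j,l)$ is a section of
$\Lambda^jT^*M\otimes\Lambda^lT^*M$. Products are taken in each factor
separately, so forms of type $(j,j)$ commute with one another. A
symmetric bilinear form has type $(1,1)$. With
$R(a,b)=[\nabla_a,\nabla_b]-\nabla_{[a,b]}$, the curvature tensor is the
form $\cR(a,b;c,d)=\ip{R(a,b)d}{c}$ of type $(2,2)$. On the unit sphere,
$\cR=\frac12g^2$.

Let $[\omega]$ be the coefficient of
$e^1\wedge\dots\wedge e^n\otimes e^1\wedge\dots\wedge e^n$ in $\omega$,
for an orthonormal coframe $(e^i)$. For a symmetric bilinear form $H$ set
\[
 M_k(H)=\frac{[\cR^kH^{n-2k}]}{k!\,(n-2k)!},\qquad0\le k\le\frac n2.
\]
Then $M_k(g)=L_k$. If $(e_i)$ is an orthonormal eigenbasis of $H$, with
eigenvalues $\lambda_i$, and $K_{ij}=K(e_i\wedge e_j)$, then
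\begin{equation}\label{eq:M1}
 M_0(H)=\det H,\qquad
 M_1(H)=\sum_{i<j}K_{ij}\prod_{l\ne i,j}\lambda_l.
\end{equation}

\subsection{Pointwise inequalities}

The next lemma applies to any algebraic curvature tensor.

\begin{lemma}\label{lem:algebra}
If $K\ge0$ and $H_i\ge0$, then $[\cR^jH_1\cdots H_{n-2j}]\ge0$ for
$j=1,2$. In particular, $M_1$ and $M_2$ are then nonnegative and
nondecreasing on nonnegative forms.

Suppose next that $P>0$, that $|K(\sigma)|\le\Lambda\det P|_\sigma$ for
all $\sigma$, and that $0\le H\le P$. Then
\begin{align}
 |M_k(H)|&\le C_n\Lambda^k\det P,\label{eq:alg1}\\
 |\cR^k|&\le C_n\Lambda^k\det P&&\text{if }P\ge g,\label{eq:alg2}\\
 |M_k(H)|&\le C_n\Lambda^{k-2}M_2(P)&&\text{if }K\ge0\text{ and }k\ge2.
 \label{eq:alg3}
\end{align}
\end{lemma}

\begin{proof}
By multilinearity we may assume $H_i=\alpha_i\otimes\alpha_i$, with the
$\alpha_i$ independent. The product is then a positive multiple of
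$\cR^j(\omega;\omega)$, where the $2j$-vector $\omega$ spans the common
kernel of the $\alpha_i$. For $j=1$ this is a sectional curvature. For
$j=2$ it is a positive multiple of the Gauss--Bonnet integrand of a
four-dimensional curvature tensor with $K\ge0$, which is nonnegative
\cite{Che55,BG64}.

Now use $P$ as the inner product. This divides $M_k(H)$ by $\det P$.
Sectional curvatures determine a curvature tensor, so the components of
$\cR$ in a $P$-orthonormal basis are at most $C_n\Lambda$. This proves
\eqref{eq:alg1}. Passing to a $g$-orthonormal eigenbasis of $P$
multiplies each component of $\cR^k$ by the geometric mean of two
products of distinct eigenvalues. If $P\ge g$, this factor is at most
$\det P$, which gives \eqref{eq:alg2}.

Finally, $\cR^2$ is symmetric and satisfies the first Bianchi identity.
Such a double form is determined by its values $\cR^2(\omega;\omega)$ on
decomposable $4$-vectors \cite[Section~2]{Kul72}. The largest absolute
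value over $P$-unit decomposable $\omega$ is therefore a norm. If
$K\ge0$, all these values are nonnegative, so each is at most the
$P$-trace of $\cR^2$, which is $2M_2(P)/\det P$. Writing
$\cR^k=\cR^2\cR^{k-2}$ proves \eqref{eq:alg3}.
\end{proof}

\subsection{The Mathai--Quillen form}

For smooth functions $\Psi$ on $\R$ and $f$ on an open set $U\subset M$,
define
\[
 \Phi_\Psi(f)=\sum_{0\le k\le n/2}
 \Psi^{(n-k)}\Bigl(-\frac12|\nabla f|^2\Bigr)M_k(\Hess f).
\]
The following lemma is a form of the Gauss--Bonnet theorem due to Mathai
and Quillen \cite{MQ86}; see also \cite[Section~1.6]{BGV92}. We include
the proof to fix the signs.

\begin{lemma}[Gauss--Bonnet identity]\label{lem:MQ}
\textup{(a)} If $f_1-f_0$ has compact support in $U$, then
\[
 \int_U\bigl(\Phi_\Psi(f_1)-\Phi_\Psi(f_0)\bigr)\dd\mu_g=0.
\]
\textup{(b)} Suppose that $\Psi=0$ on $(-\infty,-\frac12a^2]$, $a>0$, and
that $\{|\nabla f|\le a\}$ is compact in $U$. If $f$ has exactly one
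critical point, and $\Hess f>0$ there, then
\[
 \int_U\Phi_\Psi(f)\dd\mu_g
 =\int_{\R^n}\Psi^{(n)}\Bigl(-\frac12|z|^2\Bigr)\dd z.
\]
\end{lemma}

\begin{proof}
Put $W=\nabla f$, $H=\Hess f$, and $\mathcal A=-\frac12|W|^2+H+\cR$.
Define $\Psi(\mathcal A)$ by its finite Taylor expansion at
$-\frac12|W|^2$. Then $\Phi_\Psi(f)=[\Psi(\mathcal A)]$.

Let $D$ be the exterior covariant derivative in the first factor, and let
$\iota$ be contraction with $W$ in the second. We have
\[
 D\bigl(\tfrac12|W|^2\bigr)=\iota H,\qquad DH=-\iota\cR,\qquad D\cR=0.
\]
Hence $(D+\iota)\mathcal A=0$. Both operators obey the chain rule on
functions of $\mathcal A$, so $(D+\iota)\Psi'(\mathcal A)=0$. Along a
path $f_s$, put $\upsilon=1\otimes\mathrm d(\partial_sf_s)$. Then
$\partial_s\mathcal A=D\upsilon-\iota\upsilon$, and consequently
\[
 \partial_s\Psi(\mathcal A)=(D-\iota)\bigl(\upsilon\,\Psi'(\mathcal A)\bigr).
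\]
The image of $\iota$ has no component of type $(n,n)$. Thus
$\partial_s\Phi_\Psi(f_s)$ is the divergence of a vector field that
vanishes wherever $\upsilon\,\Psi'(\mathcal A)$ does.

The linear path from $f_0$ to $f_1$ gives (a). For (b), take $f_s=sf$,
$s\ge1$. The integral does not depend on $s$. As $s\to\infty$, the
support shrinks to the critical point. The term of order $k\ge1$
contributes $O(s^{-2k})$, and the substitution $z=s\nabla f$ gives the
limit of the term of order zero.
\end{proof}

\section{Positively spanning convex functions}\label{sec:systems}

Let $F_1,\dots,F_N$ be smooth functions whose gradients
$\xi_a=\nabla F_a$ span each tangent space. Put
\begin{equation}\label{eq:dual}
 \mathcal G=\sum_a\xi_a\otimes\xi_a,\qquad
 \eta^a=\mathcal G^{-1}\xi_a,\qquad G^{ab}=\ip{\eta^a}{\eta^b}.
\end{equation}
Then $\sum_a\ip{\xi_a}{w}\eta^a=w$ for every tangent vector $w$.

\begin{definition}\label{def:system}
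Let $A\ge2$ and $0<\varepsilon\le1$. Assume $K\ge-\varepsilon$ and
$\Vol B_p(1)\ge A^{-1}$. An $(A,\varepsilon)$-system at $p$ consists of
smooth functions $h,F_1,\dots,F_N$ on $B_p(1)$, with $N\le A$, such that
\begin{gather}
 |\nabla h|,\ |\nabla F_a|\le A,\qquad\Hess h\ge g,\qquad
 0\le\Hess F_a\le A\varepsilon\Hess h,\label{eq:S1}\\
 \max_a\mathrm dF_a(w)\ge|w|\quad\text{for every tangent vector }w,
 \label{eq:S2}\\
 \sup G^{ab}-\inf G^{ab}\le A\varepsilon.\label{eq:S3}
\end{gather}
A system on scale $r$ is a system for the metric $r^{-2}g$.
\end{definition}

Condition \eqref{eq:S2} gives $\mathcal G\ge\operatorname{Id}$, hence
$|G^{ab}|\le1$. In particular, \eqref{eq:S3} is automatic when
$\varepsilon=1$.

We use the approximation theorem of Greene--Wu
\cite[Propositions~2.2--2.3]{GW79} in the following form. Let a function
be locally $L$-Lipschitz, with second derivative at least $c$ along
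unit-speed geodesics. For each $\epsilon>0$, it is uniformly
$\epsilon$-close to a smooth function with gradient at most $L+\epsilon$
and Hessian at least $(c-\epsilon)g$.

\begin{lemma}\label{lem:radius}
Under the hypotheses of Theorem~\ref{thm:local}, there are $A\ge2$ and
$r\in(0,1]$, depending only on $(X,p)$, such that $M_i$ has an
$(A,1)$-system at $p_i$ on scale $r$ for all large $i$.
\end{lemma}

\begin{proof}
\emph{Step 1: lift finitely many directions.}
By compactness of $\Sigma_p$, there are $\theta\in(0,1)$ and
$\zeta_1,\dots,\zeta_N\in\Sigma_p$ such that
$\min_a\cos d(\xi,\zeta_a)\le-\theta$ for all $\xi\in\Sigma_p$. Regard
the $\zeta_a$ as points at distance one from the vertex $o$ of the
tangent cone. Every point $x$ of that cone satisfies
\[
 \min_a\frac{1-d(x,\zeta_a)^2}{2}\le-\theta\,d(o,x).
\]
Volume convergence \cite{BGP92} and Bishop--Gromov comparison give
$\nu>0$ such that $\Vol B_{p_i}(t)\ge\nu t^n$ for $t\le1$ and large $i$.

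Let $\tau>0$ be small, depending on $n,\theta,\nu$ as specified in
Step~2. Choose $r_1>0$ so small that, for large $i$, the ball of radius
two in $(M_i,r_1^{-2}g_i)$ is sufficiently close to the corresponding
ball in the cone. Work in this metric and omit $i$. Lift $\zeta_a$ to a
point $y_a$ and smooth the function $\frac12(1-d(\cdot,y_a)^2)$. We
obtain smooth functions $E_a$ on $B_p(\frac12)$ with
\begin{equation}\label{eq:Ea}
 |\nabla E_a|\le3,\qquad\Hess E_a\ge-2g,\qquad|E_a(p)|\le\tau^2,\qquad
 \min_aE_a\le-\theta\rho+\tau^2.
\end{equation}
We may also assume that $\frac12d(\cdot,y)^2$ has second derivative at
most $2$ along unit-speed geodesics in $B_p(1)$, for each $y\in B_p(1)$.

\smallskip\noindent
\emph{Step 2: the gradients span positively.}
We claim that
\begin{equation}\label{eq:span}
 \max_a\mathrm dE_a(w)\ge\tau|w|\qquad\text{on }B_p(\tau^2).
\end{equation}
Otherwise there is a unit vector $e$ at a point of $B_p(\tau^2)$ with
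$\mathrm dE_a(e)>-\tau$ for all $a$. Let $\gamma:[0,\tau]\to M$ be the
geodesic with initial velocity $e$. By \eqref{eq:Ea},
\[
 E_a(\gamma(t))\ge-4\tau^2-\tau t-t^2\ge-6\tau^2
 \qquad\text{for all }a.
\]
The last inequality in \eqref{eq:Ea} now gives
$\rho\le7\tau^2/\theta$ along $\gamma$.

Fix $y\in B_p(1)$ and put $\phi(t)=\frac12d(\gamma(t),y)^2$. The
oscillation of $\phi$ is at most $28\tau^2/\theta$. Let
$x=\gamma(\frac\tau2)$, and write $y=\exp_xw$ with $|w|=d(x,y)\le2$.
First variation and semiconcavity give
\[
 \phi\Bigl(\frac\tau2\pm\frac\tau2\Bigr)\le\phi\Bigl(\frac\tau2\Bigr)
 \mp\frac\tau2\Bigl\langle w,\dot\gamma\Bigl(\frac\tau2\Bigr)\Bigr\rangle
 +\frac{\tau^2}4.
\]
Hence $|\ip{w}{\dot\gamma(\frac\tau2)}|\le57\tau/\theta$. All these
vectors $w$ lie in a thin slab, and Jacobian comparison yields
$\Vol B_p(1)\le C_n\tau/\theta$. This is less than $\nu$ for small
$\tau$, a contradiction.

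\smallskip\noindent
\emph{Step 3: make the functions convex.}
We use Perelman's device \cite{Per93}. For small $s\le\tau^2$, define on
$B_p(s)$
\[
 \psi=\sum_a\bigl(E_a-E_a(p)+3s\bigr)^2,\qquad
 F_a=\frac2\tau\Bigl(E_a+\frac3{\tau^2}\psi\Bigr).
\]
Each bracket in $\psi$ lies in $[0,6s]$. By \eqref{eq:Ea} and
\eqref{eq:span},
\[
 |\nabla\psi|\le36Ns,\qquad\Hess\psi\ge(2\tau^2-24Ns)g.
\]
If $s\le\tau^3/(216N)$, it follows that $\Hess F_a\ge\frac2\tau g$ and
that \eqref{eq:S2} holds on $B_p(s)$. For the metric $s^{-2}g$, the
functions $s^{-1}F_a$ and $h=\frac{\tau}{2s^2}\sum_aF_a$ form an
$(A,1)$-system, with $A$ independent of $i$. Take $r=r_1s$.
\end{proof}

\begin{lemma}\label{lem:nonnegative}
Let $K\ge0$ and $\frac12<v_0\le v<1$. There is $A=A(n,v_0)$ such that,
for every $p$ and $r>0$, $M$ has an $(A,1-v)$-system at $p$ on some scale
in $[r/A,r]$.
\end{lemma}

\begin{proof}
By scaling, take $r=1$. Put $\delta=1-v$.

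\smallskip\noindent
\emph{Step 1: deficit bounded below.}
Any sequence of such pointed manifolds has a subsequence converging
without collapse. The limit has volume density at least $v_0$ at its base
point, so the space of directions there has more than half the volume of
the unit sphere. By Bishop comparison \cite{BGP92}, its radius exceeds
$\frac\pi2$. Lemma~\ref{lem:radius} and an argument by contradiction
therefore give $A_0=A_0(n,v_0)$ and an $(A_0,1)$-system on a scale in
$[1/A_0,1]$. Since $K\ge0$, this is also an
$(A_0/\delta,\delta)$-system. It remains to treat $\delta$ smaller than a
dimensional constant.

\smallskip\noindent
\emph{Step 2: small deficit.}
For such $\delta$, \cite[Lemma~3.3]{Hu26}, with $L=2$, provides a smooth
function $h_*$ and coordinates $y^1,\dots,y^n$ on $B_p(2)$, with
$y(p)=0$, such that
\[
 \begin{gathered}
 |\nabla h_*|\le3\delta,\qquad Q:=\Hess h_*+\frac\delta2g\ge0,\\
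 -n^2Q\le\Hess y^a\le n^2Q,\qquad|g_{ab}-\delta_{ab}|\le160n^2\delta.
 \end{gathered}
\]
On $B_p(1)$ put
\[
 h=\frac{h_*}\delta+2|y|^2,\qquad
 F_{\pm a}=2\sqrt n\,\bigl(\pm y^a+2n^2\delta h\bigr).
\]
Then $|\nabla h|\le C_n$ and, for small $\delta$,
\[
 \Hess h\ge\frac Q\delta-\frac g2+2g-C_nQ\ge g+\frac Q{2\delta}.
\]
Thus $0\le\Hess F_{\pm a}\le8n^{5/2}\delta\Hess h$. In the coordinates
$y$, the metric and the gradients of the $F_{\pm a}$ differ by
$O_n(\delta)$ from the Euclidean metric and the constant vectors
$\pm2\sqrt n\,\partial_a$. This gives \eqref{eq:S2} and \eqref{eq:S3}
with $\varepsilon=\delta$.
\end{proof}

\section{Curvature along families of minimum points}\label{sec:minima}

Integrating a product of Hessians by parts normally produces the term
$R(\cdot,\cdot)\nabla f$, and with it higher powers of the curvature. At
a critical point this term is absent, and one obtains an identity that is
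linear in the curvature.

\subsection{The identity}

Keep the notation \eqref{eq:dual}. Let $f_0$ be smooth and put
$f_t=f_0+\sum_at_aF_a$. Suppose that $x(t)$ depends smoothly on $t$ in an
open subset of $\R^N$, and that
\[
 \nabla f_t(x(t))=0,\qquad H:=\Hess f_t(x(t))>0.
\]
At $x(t)$, let $(e_i)$ be an orthonormal eigenbasis of $H$, with
eigenvalues $\lambda_i$, and set
\[
 \kappa=\sum_{i<j}\frac{K_{ij}}{\lambda_i\lambda_j}=\frac{M_1(H)}{\det H},
 \qquad B_a=H^{-1}\Hess F_a.
\]
We view $\kappa$, $G^{ab}$ and the traces below as functions of $t$, and
write $\partial_a=\partial/\partial t_a$.

\begin{lemma}[Identity along minimum points]\label{lem:identity}
With summation over $a$ and $b$,
\begin{equation}\label{eq:identity}
 2\kappa=-\partial_a\partial_bG^{ab}+2\,\partial_a\bigl(G^{ab}\tr B_b\bigr)
 -G^{ab}\bigl(\tr B_a\tr B_b-\tr(B_aB_b)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
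Differentiating $\nabla f_t(x(t))=0$ gives
$\partial_ax=-H^{-1}\xi_a$. Hence
\[
 \sum_a\partial_ax\otimes\eta^a=-\sum_i\lambda_i^{-1}e_i\otimes e_i.
\]
Let $D_a$ be the covariant derivative in $t_a$ along the map $x$. Since
$[D_a,D_b]=R(\partial_ax,\partial_bx)$, we obtain
\begin{equation}\label{eq:commutator}
 2\kappa=\sum_{a,b}\ip{D_aD_b\eta^b-D_bD_a\eta^b}{\eta^a}.
\end{equation}

Differentiating the identity $\sum_a\xi_a\otimes\eta^a=\operatorname{Id}$
on $M$ gives
\[
 \sum_a\ip{\xi_a}{e_j}\nabla_{e_i}\eta^a
 =-\sum_a\Hess F_a(e_i,e_j)\,\eta^a.
\]
On vector fields of $M$ we have
$D_a=-\sum_i\lambda_i^{-1}\ip{\xi_a}{e_i}\nabla_{e_i}$. Therefore
\begin{equation}\label{eq:two}
 Z:=\sum_aD_a\eta^a=\sum_a(\tr B_a)\,\eta^a,\qquad
 \sum_{a,b}\ip{D_a\eta^b}{D_b\eta^a}=\sum_{a,b}G^{ab}\tr(B_aB_b).
\end{equation}
With repeated indices summed, the product rule turns
\eqref{eq:commutator} into
\[
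 2\kappa=\partial_a\ip{Z}{\eta^a}-|Z|^2
 -\partial_b\ip{D_a\eta^b}{\eta^a}+\ip{D_a\eta^b}{D_b\eta^a}.
\]
Also $\ip{D_a\eta^b}{\eta^a}=\partial_aG^{ab}-\ip{Z}{\eta^b}$.
Substituting this and \eqref{eq:two} proves \eqref{eq:identity}.
\end{proof}

\subsection{Mass estimates}\label{sec:mass}

Fix an $(A,\varepsilon)$-system at $p$. For $0<c\le\frac12$ put
\[
 \Omega_c=\{x\in B_p(1):F_a(x)-F_a(p)<c\text{ for all }a\}.
\]
Convexity along minimizing geodesics from $p$, together with
\eqref{eq:S2}, gives $\max_a(F_a-F_a(p))\ge\rho$. Thus
\[
 B_p(c/A)\subset\Omega_c\subset B_p(c).
\]
A minimizing geodesic between two points of $\Omega_c$ stays in $B_p(1)$,
hence in $\Omega_c$.

Choose a smooth, convex, nondecreasing function on $(-\infty,c)$ that
vanishes on $(-\infty,\frac c2]$ and tends to infinity at $c$. Let
$\beta_c$ be the sum of its compositions with the $F_a-F_a(p)$. Then
$\beta_c$ is a proper convex function on $\Omega_c$ and vanishes on
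$\Omega_{c/2}$. The proper function $h+\beta_c$ has a single critical
point, a nondegenerate minimum, so $\Omega_c$ is diffeomorphic to $\R^n$.

Put $\varrho=\frac1{8A}$. Let $\mathcal F$ be the convex set of smooth
functions $f$ on $\Omega_{1/4}$ with $\Hess f\ge0$ and $|\nabla f|\le1$.
For a positive definite form $P$ at $x$, and for $f\in\mathcal F$, define
\[
 q(x,P)=\max_{\sigma\subset T_xM}\frac{K(\sigma)+\varepsilon}{\det P|_\sigma},
 \qquad P_f=\Hess f+g,\qquad q_f(x)=q(x,P_f(x)).
\]
The function $q(x,\cdot)$ is nonnegative, nonincreasing and homogeneous
of degree $-2$. It is convex because $\log\det$ is concave.

\begin{proposition}[Mass estimates]\label{prop:mass}
There is $C=C(n,A)$ such that every $f\in\mathcal F$ satisfies
\begin{equation}\label{eq:mass}
 \int_{B_p(\varrho)}\det P_f\dd\mu_g\le C,\qquad
 \int_{B_p(\varrho)}q_f\det P_f\dd\mu_g\le C\varepsilon.
\end{equation}
\end{proposition}

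\begin{proof}
Let $M_1^+$ be the expression $M_1$ formed with the curvature tensor
$\cR+\frac\varepsilon2g^2$, whose sectional curvatures $K+\varepsilon$
are nonnegative. The quotient $M_1^+(P)/\det P$ is the sum of its
sectional values over the coordinate planes of any $P$-orthonormal basis.
Every plane is such a coordinate plane, so
\begin{equation}\label{eq:qM}
 q(x,P)\det P\le M_1^+(P).
\end{equation}

\smallskip\noindent
\emph{Step 1: integrate the identity in the parameters.}
For $t\in(0,\infty)^N$ consider
\[
 f_t=f+h+\beta_{1/4}+\sum_at_aF_a\qquad\text{on }\Omega_{1/4}.
\]
This function is proper and bounded below, and
$\Hess f_t\ge\Hess h\ge g$. It has exactly one critical point $x(t)$,
which is smooth in $t$. By \eqref{eq:S1}, $0\le\Hess F_a\le A\varepsilon
H$, so
\[
 |\tr B_a|\le nA\varepsilon,\qquad|\tr(B_aB_b)|\le nA^2\varepsilon^2.
\]
Put $T=3+4A^2$, and fix a nonnegative function
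$\chi\in C_c^\infty((0,\infty)^N)$ equal to one on $[1,T]^N$. Multiply
\eqref{eq:identity} by $\chi$ and integrate by parts. In the first term
we may subtract the constant $G^{ab}(p)$ and use \eqref{eq:S3}. This
gives $\int\chi\kappa\dd t\le C\varepsilon$. Since $H\ge g$, the function
\[
 \kappa^+=\frac{M_1^+(H)}{\det H}\ge0
\]
is at most $\kappa+\binom n2\varepsilon$. Hence
\begin{equation}\label{eq:parameter}
 \int_{[1,T]^N}\kappa^+\dd t\le C\varepsilon.
\end{equation}

\smallskip\noindent
\emph{Step 2: return to the manifold.}
The map $t\mapsto x(t)$ is a submersion, with normal Jacobian
\[
 \frac{\sqrt{\det\mathcal G}}{\det H}\le\frac{C}{\det H}.
\]
Fix $y\in B_p(\varrho)$. The barrier $\beta_{1/4}$ vanishes near $y$, so
the fiber over $y$ consists of the positive solutions of
\[
 \sum_at_a\xi_a(y)=-\nabla(f+h)(y).
\]
By \eqref{eq:S2}, the convex hull of the $\xi_a(y)$ contains the unit
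ball. The vector $-\nabla(f+h)-2\sum_a\xi_a$ has length at most $4A^2$,
and is therefore a combination of the $\xi_a$ with coefficients in
$[0,4A^2]$. Thus the fiber meets $[2,T-1]^N$. It contains a unit ball of
dimension $N-n$ lying in $[1,T]^N$.

On this fiber $H\ge P_f(y)$. By Lemma~\ref{lem:algebra},
$\det H\ge\det P_f$ and $M_1^+(H)\ge M_1^+(P_f)$. The coarea formula
gives
\[
 \int_{B_p(\varrho)}\det P_f\dd\mu_g\le CT^N,\qquad
 \int_{B_p(\varrho)}M_1^+(P_f)\dd\mu_g\le C\int_{[1,T]^N}\kappa^+\dd t.
\]
Now \eqref{eq:qM} and \eqref{eq:parameter} prove \eqref{eq:mass}.
\end{proof}

\section{Domination by a convex function}\label{sec:domination}

We keep the system and the notation of Section~\ref{sec:mass}. The
following transport theorem is used only for the cost $\frac12d^2$.

\begin{quotedtheorem}[McCann \cite{McC01};
Cordero-Erausquin--McCann--Schmuckenschl\"ager
{\cite[Theorem~4.2]{CMS01}}]
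Let $a$ and $b$ be probability densities on $M$ supported in a compact
set $E$. There is a function
\[
 \varphi(x)=\inf_{y\in E}\Bigl(\frac12d(x,y)^2-\psi(y)\Bigr)
\]
such that $y(x)=\exp_x(-\nabla\varphi)$ transports $a$ to $b$. At almost
every point where $a>0$, the point $y=y(x)$ is not a cut point of $x$,
the form $\Hess\frac12d(\cdot,y)^2-\Hess\varphi$ is nonnegative, and
\[
 a(x)=b(y)\,J\det\Bigl(\Hess\frac12d(\cdot,y)^2-\Hess\varphi\Bigr).
\]
Here $J$ is the Jacobian of $\exp_x$ at $-\nabla\varphi$, and
$\Hess\varphi$ is the Alexandrov Hessian.
\end{quotedtheorem}

\subsection{From integral bounds to a pointwise bound}

\begin{proposition}[Domination]\label{prop:domination}
If $M$ has an $(A,\varepsilon)$-system at $p$, there is a smooth function
$u$ on $B_p(\frac\varrho2)$ with
\[
 |\nabla u|\le1+A,\qquad\Hess u\ge g,\qquad
 |K(\sigma)|\le C\varepsilon\det\Hess u|_\sigma,
\]
where $C=C(n,A)$. Moreover,
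$\int_{B_p(\varrho/2)}|\cR^k|\dd\mu_g\le C\varepsilon^k$ for
$1\le k\le\frac n2$.
\end{proposition}

\begin{proof}
\emph{Step 1: smoothing.}
Fix a diffeomorphism $\Omega_{1/2}\cong\R^n$ and an even nonnegative
mollifier $\zeta_s$ in these coordinates. Constants $C_M$ may depend on
the metric and on this chart.

Let $\mathcal F_0$ be the set of functions on $\Omega_{1/2}$ that are
locally $\frac12$-Lipschitz and have second derivative at least
$(8A+4)^{-1}$ along unit-speed geodesics. Such a function $f$ is locally
semiconvex in the chart, so the singular part of $D^2f$ is nonnegative.
We write $\Hess f=D^2_{\mathrm{ac}}f-\Gamma\,Df$, and define $P_f$ and
$q_f$ almost everywhere. For $f_s=f*\zeta_s$ and small $s$,
\begin{equation}\label{eq:mollify}
 \Hess f_s\ge(\Hess f)*\zeta_s-C_Ms\,g\qquad\text{on }\Omega_{1/4},
\end{equation}
because the Christoffel symbols are smooth and $Df$ is bounded. Hence
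there is $s_0>0$, independent of $f\in\mathcal F_0$, such that
$f_s\in\mathcal F$ for $s\le s_0$. Also $\Hess f_s\to\Hess f$ almost
everywhere. By Fatou's lemma, \eqref{eq:mass} holds for all
$f\in\mathcal F_0$.

After decreasing $s_0$, \eqref{eq:mollify} gives
$P_{f_s}\ge\frac12P_f*\zeta_s$. In the chart, $q(x,P)$ is Lipschitz in
$x$, uniformly over matrices $P$ with a fixed positive lower bound.
Homogeneity and Jensen's inequality therefore give
\begin{equation}\label{eq:Jensen}
 q_{f_s}\le4\,q_f*\zeta_s+C_Ms\qquad\text{on }\Omega_{1/4}.
\end{equation}

\smallskip\noindent
\emph{Step 2: one probability measure at a time.}
Put $E_0=\overline{B_p(\varrho/2)}$. We claim that there is
$C_1=C_1(n,A)$ such that every probability measure $m$ on $E_0$ satisfies
\begin{equation}\label{eq:onemeasure}
 \inf_{f\in\mathcal F}\int q_f\dd m\le C_1\varepsilon.
\end{equation}
Fix $s\le s_0$ so small that $C_Ms\le\varepsilon$ and that the
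coordinate convolution $m*\zeta_s$ is supported in $B_p(\varrho)$. Let
$a$ be its density with respect to $\mu_g$. Let $b\le A$ be the uniform
probability density on $B_p(1)$. Apply the transport theorem with
$E=\overline{B_p(1)}$.

All distances involved are at most two, and $K\ge-1$. On $B_p(1)$, the
function $\varphi$ is thus $2$-Lipschitz and has second derivative at
most $3$ along unit-speed geodesics. Hessian and Jacobian comparison give
\[
 a\le C\det(3g-\Hess\varphi)\qquad\text{almost everywhere}.
\]
Consequently,
\[
 f=\frac{4h-\varphi}{8A+4}\in\mathcal F_0,\qquad a\le C\det P_f.
\]
By \eqref{eq:Jensen} and \eqref{eq:mass},
\[
 \int q_{f_s}\dd m\le4\int q_f\,a\dd\mu_g+\varepsilon
 \le C\int_{B_p(\varrho)}q_f\det P_f\dd\mu_g+\varepsilon\le C_1\varepsilon.
\]
This proves \eqref{eq:onemeasure}.

\smallskip\noindent
\emph{Step 3: separate convex sets.}
Since $q_f$ is convex in $f$, the set
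\[
 \mathcal K=\{\phi\in C(E_0):\phi\ge q_f\text{ for some }f\in\mathcal F\}
\]
is convex. Suppose it is disjoint from the open convex set
$\mathcal O=\{\phi<(C_1+1)\varepsilon\}$. The Hahn--Banach theorem gives
a nonzero signed measure $m$ whose values on $\mathcal K$ are at least
its supremum on $\mathcal O$. That supremum is finite, so $m\ge0$, and we
normalize $m$ to have mass one. Then
$\int q_f\dd m\ge(C_1+1)\varepsilon$ for every $f\in\mathcal F$,
contrary to \eqref{eq:onemeasure}.

Hence some $f\in\mathcal F$ has $q_f<(C_1+1)\varepsilon$ on $E_0$. Since
$K\ge-\varepsilon$ and $P_f\ge g$, we obtain
\[
 |K(\sigma)|\le(C_1+1)\varepsilon\det P_f|_\sigma\qquad\text{on }E_0.
\]
The function $u=f+h$ satisfies $\Hess u\ge P_f$ and has the stated
properties. Finally, \eqref{eq:alg2} gives
$|\cR^k|\le C\varepsilon^k\det P_f$, and the first estimate in
\eqref{eq:mass} bounds the integral.
\end{proof}

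\subsection{Proofs of the integral estimates}

Replacing $g$ by $r^2g$ and $u$ by $ru$ preserves $|\nabla u|$ and the
ratio of $K(\sigma)$ to $\det\Hess u|_\sigma$. It multiplies
$\int|\cR^k|\dd\mu_g$ by $r^{n-2k}$.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Apply Proposition~\ref{prop:domination} to the systems of
Lemma~\ref{lem:radius}. Divide $u$ by $1+A$ and undo the rescaling.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Alesker}]
Suppose that the integrals tend to infinity along a sequence. A
subsequence converges without collapse to a compact space $X$. By volume
convergence and Bishop--Gromov comparison, the volume density of $X$ is
at least $v_0$ everywhere. Thus Theorem~\ref{thm:local} applies at each
point of $X$. Finitely many of the resulting balls, with their radii
halved, cover $X$. The corresponding full balls cover the manifolds far
along the subsequence, which bounds the integrals, a contradiction.
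\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
If $v=1$, then $M$ is Euclidean and there is nothing to prove. Otherwise
Lemma~\ref{lem:nonnegative} gives an $(A,1-v)$-system at $p$ on a scale
between $2r/\varrho$ and $2Ar/\varrho$. Proposition~\ref{prop:domination}
and scaling give \eqref{eq:global-domination} and \eqref{eq:global}.

For the last assertion, $(M,r_j^{-2}g,p)$ converges to the asymptotic
cone along every sequence $r_j\to\infty$. Apply Theorem~\ref{thm:local}
at the vertex, and recall that its constants depend only on the cone.
\end{proof}

We record one more consequence for the next section. Let $K\ge0$ and
$\frac12<v_0\le v<1$, and let $f$ be smooth and convex on $B_p(2r)$, with
$|\nabla f|\le1$. Then
\begin{equation}\label{eq:MA}
 \int_{B_p(r)}\det\Hess f\dd\mu_g\le C(n,v_0).
\end{equation}
Indeed, $B_p(r)$ is covered by a bounded number of balls of radius
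$\varrho r/A$ with centers in $B_p(r)$. At each center apply
Lemma~\ref{lem:nonnegative} and the first estimate in \eqref{eq:mass},
noting that the integral in \eqref{eq:MA} is scale invariant.

\begin{remark}
The radius hypothesis enters only through Lemma~\ref{lem:radius}. That
lemma fails for smoothings of a two-dimensional cone of angle at most
$\pi$, and of its products with Euclidean spaces. We know no
counterexample to the conclusions of Theorem~\ref{thm:local} at such
points.
\end{remark}

\section{The sharp asymptotic bound near maximal volume growth}
\label{sec:sharp}

In this section $n\ge4$, $K\ge0$, and $0<\delta=1-v\le\frac14$. The
positive constants $c$ and $C$ depend only on $n$. We will decrease the
allowed size of $\delta$ twice.

\subsection{Almost quadratic convex functions}

We need convex functions that behave like $\frac12\rho^2$ on large
scales.

\begin{quotedtheorem}[Nepechiy
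{\cite[Definition~1.1 and Proposition~1.2]{Nep19}}]
Let $o$ be a point of an $n$-dimensional Alexandrov space $X$ without
boundary, and let $\epsilon>0$. There is $R>0$ with the following
property. Suppose that $n$-dimensional Alexandrov spaces $(X_j,p_j)$ with
a common lower curvature bound converge to $(X,o)$. For large $j$, there
is a $2R$-Lipschitz, $(-2+\epsilon)$-concave function $f_j$ on
$B_{p_j}(R)$, with $f_j(p_j)=0$, such that
\[
 -d(p_j,\cdot)^2\le f_j\le-(1-2\epsilon)\,d(p_j,\cdot)^2
\]
outside a ball about $p_j$ whose radius tends to zero.
\end{quotedtheorem}

Let $r_j\to\infty$ and $g_j=r_j^{-2}g$. In the rest of the paper, $B(t)$,
$\rho$, and all tensors and integrals over $B(t)$ refer to $(M,g_j,p)$.
The asymptotic cone is a noncollapsed limit of manifolds, so it has no
boundary. Apply the theorem at its vertex, rescale the ball of radius $R$
to have radius ten, and smooth $-\frac12f_j$. A diagonal choice of
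$\epsilon$ gives $\epsilon_j\to0$ and smooth functions $\phi_j$ on $B(9)$
with
\begin{equation}\label{eq:phi}
 \Hess\phi_j\ge(1-\epsilon_j)g_j,\qquad
 \Bigl|\phi_j-\frac12\rho^2\Bigr|\le\epsilon_j.
\end{equation}
It follows that
\begin{equation}\label{eq:gradphi}
 \bigl||\nabla\phi_j|-\rho\bigr|\le3\sqrt{\epsilon_j}
 \qquad\text{on }B(8).
\end{equation}
For the upper bound on $|\nabla\phi_j|$, use convexity along the geodesic
of length $\sqrt{\epsilon_j}$ in the direction of $\nabla\phi_j$. For the
lower bound, use the same length along a minimizing geodesic toward $p$.

By Theorem~\ref{thm:global}, there are also smooth functions $u_j$ on
$B(9)$ with
\begin{equation}\label{eq:uj}
 |\nabla u_j|\le1,\qquad\Hess u_j>0,\qquad
 K(\sigma)\le C\delta\det\Hess u_j|_\sigma.
\end{equation}

\subsection{Control of the quadratic term}

For the original metric $g$, define the scale-invariant quantity
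\[
 Y(r)=\sup_f\int_{B_p(r)}M_2(\Hess f)\dd\mu_g,
\]
where $f$ ranges over the smooth convex functions on $B_p(2r)$ with
$|\nabla f|\le1$. Let $u$ satisfy \eqref{eq:global-domination} on
$B_p(2r)$. By \eqref{eq:alg1},
$M_2(\Hess f)\le C\delta^2\det\Hess(f+u)$. Thus \eqref{eq:MA} bounds $Y$
from above, and the choice $f=u$ bounds it from below:
\begin{equation}\label{eq:Y}
 c\,r^{4-n}\int_{B_p(r)}L_2\dd\mu_g\le Y(r)\le C\delta^2.
\end{equation}
The function $\phi_j+u_j$ is convex, with gradient at most ten on $B(8)$.
Hence
\begin{equation}\label{eq:outer}
 \int_{B(4)}M_2\bigl(\Hess(\phi_j+u_j)\bigr)\le CY(4r_j).
\end{equation}

\begin{lemma}\label{lem:comparison}
If $\delta$ is smaller than a dimensional constant, then for large $j$,
\[
 Y(r_j)\le C\int_{B(2)}M_2(\Hess\phi_j)+C\delta^{1/4}Y(4r_j).
\]
\end{lemma}

\begin{proof}
Omit the index $j$. Let $f$ be smooth and convex on $B(2)$, with
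$|\nabla f|\le1$ and $f(p)=0$. By \eqref{eq:phi},
\[
 f\ge8\phi-6+\frac12\quad\text{on }B(1),\qquad
 f\le8\phi-6-\frac12\quad\text{on }B(2)\setminus B\Bigl(\frac32\Bigr).
\]
A regularized maximum of $f$ and $8\phi-6$ is therefore a smooth convex
function $\tilde f$ that equals $f$ on $B(1)$ and $8\phi-6$ outside
$B(\frac32)$. Put $s=\delta^{1/4}$ and
\[
 f_0=8\phi-6+su,\qquad f_1=\tilde f+su.
\]
Both functions have gradient at most $18$ on $B(2)$, and Hessian at least
$s\Hess u$. By \eqref{eq:uj},
$K(\sigma)\le C\delta^{1/2}\det\Hess f_i|_\sigma$ for $i=0,1$.

Take $\Psi(a)=a^{n-2}/(n-2)!$. The terms of orders zero and one vanish,
and
\[
 \Phi_\Psi(f_i)=M_2(\Hess f_i)
 +\sum_{k\ge3}\frac{(-\frac12|\nabla f_i|^2)^{k-2}}{(k-2)!}M_k(\Hess f_i).
\]
For small $\delta$, \eqref{eq:alg3} gives
\[
 \frac12M_2(\Hess f_i)\le\Phi_\Psi(f_i)\le\frac32M_2(\Hess f_i).
\]
Lemma~\ref{lem:MQ}(a) and the monotonicity of $M_2$ now yield
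\[
 \int_{B(1)}M_2(\Hess f)\le\int_{B(2)}M_2(\Hess f_1)
 \le3\int_{B(2)}M_2(\Hess f_0).
\]
All mixed terms in the expansion of $M_2(\Hess f_0)$ are nonnegative by
Lemma~\ref{lem:algebra}. Consequently,
\[
 M_2(\Hess f_0)\le8^{n-4}\bigl[M_2(\Hess\phi)+sM_2(\Hess(\phi+u))\bigr].
\]
Use \eqref{eq:outer} and take the supremum over $f$.
\end{proof}

\subsection{The proof of the sharp inequality}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
The case $v=1$ is Euclidean, so assume $\delta>0$. By \eqref{eq:Y},
$Y_\infty=\limsup_{r\to\infty}Y(r)$ is finite. Choose $r_j\to\infty$ with
$Y(r_j)\to Y_\infty$. Then $\limsup_jY(4r_j)\le Y_\infty$.

\smallskip\noindent
\emph{Step 1: apply the Gauss--Bonnet identity.}
Fix a smooth $\Psi$ that vanishes on $(-\infty,-\frac92]$ and has
$\Psi^{(n)}>0$ on $(-\frac92,\infty)$. Put
\[
 w_k(t)=\Psi^{(n-k)}\Bigl(-\frac{t^2}2\Bigr),\qquad
 \alpha=n\omega_n\int_0^\infty w_0(t)\,t^{n-1}\dd t.
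\]
Each $w_k$ is positive on $[0,3)$ and zero on $[3,\infty)$. For large
$j$, \eqref{eq:gradphi} shows that $\{|\nabla\phi_j|\le3\}\cap B(4)$ is
compact. By \eqref{eq:phi}, $\phi_j$ attains its minimum in $B(4)$. It
has no other critical point there, since minimizing geodesics between
points of $B(4)$ stay in $B(8)$. Lemma~\ref{lem:MQ}(b) gives
\begin{equation}\label{eq:sum}
 \alpha=\sum_kJ_k,\qquad
 J_k=\int_{B(4)}w_k(|\nabla\phi_j|)\,M_k(\Hess\phi_j).
\end{equation}

\smallskip\noindent
\emph{Step 2: the first two terms.}
By \eqref{eq:M1} and \eqref{eq:phi},
\[
 M_0(\Hess\phi_j)\ge(1-\epsilon_j)^n,\qquad
 M_1(\Hess\phi_j)\ge(1-\epsilon_j)^{n-2}\frac S2.
\]
For each $t>0$, the definition of $v$ and \eqref{eq:limit} give
\[
 \Vol B(t)\longrightarrow v\omega_nt^n,\qquad
 \int_{B(t)}S\longrightarrow\mathcal L\,t^{n-2}.
\]
By \eqref{eq:gradphi}, we may replace $w_k(|\nabla\phi_j|)$ by
$w_k(\rho)$ in the limit. Since $w_1'=-tw_0$, integration by parts yields
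\begin{equation}\label{eq:firsttwo}
 \begin{aligned}
 \liminf_jJ_0&\ge\alpha v,\\
 \liminf_jJ_1&\ge\frac{\mathcal L}2(n-2)\int_0^\infty w_1(t)\,t^{n-3}\dd t
 =\frac{\alpha\mathcal L}{2n\omega_n}.
 \end{aligned}
\end{equation}

\smallskip\noindent
\emph{Step 3: absorb the remaining terms.}
The weight $w_2(|\nabla\phi_j|)$ has a positive lower bound on $B(2)$,
and $M_2\ge0$. Lemma~\ref{lem:comparison} therefore gives
\[
 J_2\ge cY(r_j)-C\delta^{1/4}Y(4r_j).
\]
For $k\ge3$, apply \eqref{eq:alg3} with $H=\Hess\phi_j$ and
$P=\Hess(\phi_j+u_j)$. By \eqref{eq:uj} and \eqref{eq:outer},
\[
 |J_k|\le C\delta\,Y(4r_j).
\]
If $\delta\le\delta_n$, with $\delta_n$ sufficiently small, we conclude
that
\[
 \liminf_j\sum_{k\ge2}J_k\ge\bigl(c-C\delta^{1/4}\bigr)Y_\infty
 \ge\frac c2Y_\infty.
\]
Together with \eqref{eq:sum} and \eqref{eq:firsttwo}, this proves
\[
 v+\frac{\mathcal L}{2n\omega_n}+\frac{c}{2\alpha}Y_\infty\le1.
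\]
The lower bound in \eqref{eq:Y} gives \eqref{eq:sharp}.

Finally, let $N^2$ be a smoothed convex cone with asymptotic volume ratio
$v$. Then $\int_NS=4\pi(1-v)$. On $N\times\R^{n-2}$ we have $L_2=0$ and
$\mathcal L=4\pi\omega_{n-2}(1-v)=2n\omega_n(1-v)$, so equality holds.
\end{proof}

\begin{remark}
Steps 1 and 2 apply to every $v>0$. Smallness of $1-v$ is needed only to
show that the terms of order at least three cannot outweigh the term of
order two. A proof of \eqref{eq:CV} for all $v$ along these lines would
require a different reason for the sign of their sum.
\end{remark}

\end{document}
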